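\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\title{Interacting phases of Majorana fermions:\\ The free-to-interacting map in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\FH}{\operatorname{FH}}
\newcommand{\Ev}{\operatorname{Ev}}
\newcommand{\Pur}{\operatorname{Pur}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
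\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Pin}{\operatorname{Pin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
Freed and Hopkins predict which free fermion phases survive interactions, using a map from $K$-theory to the Anderson dual of twisted spin bordism. The prediction assumes that lattice models are described by field theories. We prove, without this assumption, that their invariant is an invariant of interacting lattice phases in three spatial dimensions: if two band structures with the same weak Chern numbers are connected by a symmetric evolution with interactions of any strength, then their Freed--Hopkins invariants agree. The symmetry group may combine any compact Lie group, time reversal and any magnetic space group. The proof does not need a classification of interacting phases. It reduces all symmetry groups to two universal ones, and treats those by a homotopy coherent CRT theorem for two-dimensional invertible states of fermions.
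\end{abstract}

\tableofcontents

\section{Introduction}

Topological phases of free fermions are classified by $K$-theory \cite{Kitaev09,FreedMoore,Thiang}. Stehouwer \cite{Stehouwer} developed this classification for neutral fermions with an arbitrary fermionic symmetry group, with the aim of comparing it with interacting phases. The comparison is not injective, as Fidkowski and Kitaev discovered \cite{FK}. Building on \cite{KTTW}, Freed and Hopkins \cite{FH} proposed that it is the Anderson dual of the Atiyah--Bott--Shapiro orientation. Their framework has been extended to spatial symmetries \cite{FHspatial,Debray}, and the map has been computed for further symmetry groups \cite{DKS}.

These works assume that an interacting lattice phase is described by an invertible field theory. On the lattice the proposal makes two claims. Free phases with equal invariants should be connected by interactions, and free phases with different invariants should never be. The second claim concerns all interacting Hamiltonians at once. We prove it in three spatial dimensions, for internal and crystalline symmetries alike.

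\begin{theorem}[Theorem \ref{th:main}]
Let $J_1,J_2$ be gapped band structures in three dimensions with the same weak Chern numbers. Let $G$ be a closed subgroup of their symmetry group containing $(-1)^F$. If their ground states are related by a $G$-symmetric interacting evolution, possibly after adding ancillas, then their Freed--Hopkins invariants for $G$ agree.
\end{theorem}

The condition on weak Chern numbers is automatic in the presence of time reversal. The theorem covers strong, weak and higher-order phases, nonsymmorphic space groups, and all extensions of these groups by internal symmetries and fermion parity. In each case the Freed--Hopkins map gives a rigorous lower bound for the interacting classification.

The difficulty is that invertible phases are not classified even in two dimensions and without symmetry. An unknown two-dimensional phase might provide a symmetric gapped surface for a three-dimensional phase which field theory declares nontrivial. We first show that this is the only possible failure, and that the classes it could trivialize are pulled back from one of two universal symmetry groups. For those groups all invariants are Stiefel--Whitney numbers. To evaluate such numbers on lattice states we need Thom isomorphisms for real line bundles. They come from our second result, a lattice version of the CRT theorem.

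\begin{theorem}[Theorem \ref{th:crt}]
Let $\cE$ be the spectrum of two-dimensional invertible states of fermions (Definition \ref{def:E}). Let $\Z_2^n$ act on $\cE$ through $n$ anticommuting time reversals of square one. This action is equivalent to the action on $S^{n-W}\wedge\cE$, where $W$ is the sum of the $n$ sign representations and the action on the factor $\cE$ is trivial.
\end{theorem}

The closest lattice results in the literature are in lower dimensions. Bourne and Ogata \cite{BourneOgata} and Ogata \cite{Ogata} construct indices for fermionic phases with finite symmetry groups in one and two dimensions. Sopenko \cite{Sopenko24} shows that two-dimensional free states with Chern number not divisible by $48$ remain nontrivial; see also \cite{JST}. We use several ideas from elsewhere. That invertible states form a spectrum is due to Kitaev \cite{Kitaev13}; see \cite{GJF} for its consequences and Kubota \cite{Kubota25} for a rigorous model. Our treatment of evolutions follows Kapustin and Sopenko \cite{KS}. Most importantly, Sopenko \cite{Sopenko25} showed for two-dimensional spin systems that, when locality is imposed only on angles at infinity, canonical purification gives reflection positive representatives and complex conjugation gives inverses. Theorem \ref{th:crt} extends this to fermions and from phases to the whole spectrum.

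Section \ref{sec:setting} defines the two equivalence relations being compared. Section \ref{sec:plane} constructs $\cE$ and computes its higher homotopy groups. Section \ref{sec:crt} proves the CRT theorem. Section \ref{sec:reduction} passes from three dimensions to two, and Section \ref{sec:comparison} proves the main theorem. Section \ref{sec:outlook} lists what is left open.

\subsubsection*{Conventions}

Tensor products are graded and states are even. Automorphisms act on states from the right, by composition. For a spectrum $\mathcal T$ with an action of $G$ we write $H^0(BG;\mathcal T)=\pi_0\mathcal T^{hG}$. A square of connective spectra is called cartesian if the underlying square of spaces is homotopy cartesian.

\section{Free and interacting phases}\label{sec:setting}

\subsection{Symmetries and polarizations}

\begin{definition}
A \emph{crystallographic fermionic group} is a Lie group $\hat G$ with
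\begin{itemize}
\item a central element $(-1)^F$ of order two;
\item a homomorphism $\theta\colon\hat G\to\Z_2$ with $\theta((-1)^F)=0$, which records time reversal;
\item an isometric action on $\R^3$ whose image is a space group, and whose kernel is compact and contains $(-1)^F$.
\end{itemize}
We assume that $\ker\theta$ contains a subgroup $L\cong\Z^3$ acting as a lattice of translations.
\end{definition}

Throughout, $G\subseteq\hat G$ is a closed subgroup containing $(-1)^F$, and $G_b=G/(-1)^F$. Only $G$ has to be respected by the interactions, and it need not contain any translations. We write $V$ for the linear part of the action on $\R^3$, and $w=\theta+w_1(V)\colon G\to\Z_2$.

A \emph{Majorana space} is a real Hilbert space $M=\bigoplus_x M_x$. Here $x$ runs through a discrete $\hat G$-invariant subset of $\R^3$, each $M_x$ is finite-dimensional, and $\hat G$ acts compatibly and orthogonally with $(-1)^F=-1$. As in \cite{Stehouwer}, a flattened gapped Hamiltonian is a \emph{polarization}: an orthogonal complex structure $J$ with $gJ=(-1)^{\theta(g)}Jg$. We require its matrix elements to decay faster than any power of the distance. Its ground state $\psi_J$ is a pure state on the Clifford $C^*$-algebra of $M$.

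A free phase is a formal difference $(J_1,J_2)$ of polarizations on $M$. Restricting to $L$ gives a class in $KR^{-2}(T^3)\cong\Z_2^4\oplus\Z^3$. We say that $J_1$ and $J_2$ have the \emph{same weak Chern numbers} if this class is torsion.

It is convenient to have an on-site reference state. Let $\hat G$ act on $M\oplus M$ by $g\oplus(-1)^{\theta(g)}g$, and put
\begin{equation}\label{eq:double}
J=\begin{pmatrix}J_1&0\\0&-J_2\end{pmatrix},\qquad J_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
Both are symmetric polarizations. Since $J_2\oplus(-J_2)$ anticommutes with $J_0$, it can be rotated into $J_0$ through symmetric polarizations. Hence $(J,J_0)$ represents the same phase as $(J_1,J_2)$.

\subsection{Interactions}\label{sec:interactions}

A \emph{lattice system} is a countable set $\Lambda$ of sites with positions $x_i\in\R^3$, with a bounded number of sites in each unit ball. Each site carries a finite-dimensional super Hilbert space $H_i$ and an even unit vector $\Omega_i$. We write $\cA(\Lambda)=\bigotimes_i\End(H_i)$ for the quasi-local algebra, and $\omega_0$ for the product state of the $\Omega_i$, called the \emph{vacuum}.

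An \emph{interaction} is a family of even self-adjoint elements $h_i$ such that, for every $k$, the seminorms
\[
\|h_i\|+\sup_r\,(1+r)^k\operatorname{dist}\big(h_i,\cA(\text{ball of radius $r$ about $x_i$})\big)
\]
are bounded uniformly in $i$. It is \emph{confined near} $Y\subseteq\R^3$ if they decay faster than any power of $d(x_i,Y)$. An \emph{evolution} is the automorphism generated by an interaction depending smoothly on time. These notions make sense for Clifford algebras as well.

\begin{definition}\label{def:equivalent}
We call $J_1$ and $J_2$ \emph{equivalent under $G$-symmetric interactions} if there are a lattice system with a $G$-action preserving its vacuum, and an evolution $\alpha_s$ commuting with $G$ for all $s\in[0,1]$, such that
\[
(\psi_{J_1}\otimes\omega_0)\,\alpha_1=\psi_{J_2}\otimes\omega_0 .
\]
The group acts on the ancillas by permuting sites compatibly with their positions and by on-site unitary or anti-unitary maps, with uniformly bounded infinitesimal generators.
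\end{definition}

This is the usual definition of an interacting phase. Quasi-adiabatic continuation produces such an evolution from a symmetric path of gapped Hamiltonians \cite{BMNS}.

Let $\Ev[Y]$ be the simplicial group of evolutions confined near $Y$ whose generators depend smoothly on a point of a simplex. Let $\Pi=\R^2\times 0$, and let $Y_\pm$ be the two half-spaces it bounds. We use the following standard consequences of Lieb--Robinson bounds \cite{KS,NSY}.
\begin{enumerate}
\item[(E1)] $\Ev[Y]$ is normal in $\Ev[\R^3]$. Logarithmic derivatives of its elements are interactions confined near $Y$, and conjugation by evolutions preserves confinement.
\item[(E2)] If two generators differ by an interaction confined near $Y$, the evolutions differ by an element of $\Ev[Y]$. In particular $\Ev[\R^3]=\Ev[Y_+]\Ev[Y_-]$.
\item[(E3)] $\Ev[Y_+]$ and $\Ev[Y_-]$ commute modulo $\Ev[\Pi]$.
\end{enumerate}

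\subsection{Stabilization and Borel classes}\label{sec:stab}

We use three kinds of systems: lattice systems, the free systems of Section \ref{sec:FH} and the planar systems of Section \ref{sec:plane}. For the first two, positions matter only up to bounded displacement. An isomorphism is a bijection of sites compatible with positions, together with on-site isomorphisms preserving the vacuum. Allowing families of on-site isomorphisms, each kind forms a simplicial groupoid which is symmetric monoidal under disjoint union.

Complex conjugation and the natural automorphism $(-1)^F$ define an action on these groupoids of a $2$-group $\Gamma$ with $\pi_0\Gamma=\pi_1\Gamma=\Z_2$. A fermionic group determines a map $BG_b\to B\Gamma$. A lattice or free system with a $G$-action is a homotopy fixed point for the resulting action through $\Gamma\times O(3)$.

By a \emph{theory} $\mathcal T$ we mean an assignment to each system of a simplicial set of families of states. It has to be natural, contain the vacuum and be closed under stacking. A family always counts as belonging to a theory if it does so after adding ancillas in the vacuum. Our theories are also preserved by the sitewise path $\exp(i\pi s(1-\mathrm{swap})/2)$ which exchanges two copies of a system, or by its one-particle analogue.

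Call a family of systems a \emph{universe} if it contains each system infinitely often, up to isomorphism. For a universe $\mathcal U$, let $\mathcal T(\mathcal U)$ be the union over finite subfamilies. The swap paths move any finite complex of states into a given subuniverse, and they fix the states which are already there. So embeddings of universes induce weak equivalences. The category of universes is contractible, by the zigzag $\mathcal U\to\mathcal U\sqcup\mathcal U_0\leftarrow\mathcal U_0$. Therefore $\operatorname{hocolim}_{\mathcal U}\mathcal T(\mathcal U)$ is equivalent to each $\mathcal T(\mathcal U)$. We denote it by $\mathcal T$ again. Stacking makes it an $E_\infty$-space, and so a connective spectrum if it is grouplike. Monoidal maps of theories induce $E_\infty$-maps, by adding a variable universe in the target.

A $G$-invariant state of the theory now has a \emph{Borel class} in $H^0(BG_b;\mathcal T)$. This class is additive, constant along $G$-invariant paths and zero for the vacuum.

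\subsection{The Freed--Hopkins invariant}\label{sec:FH}

A \emph{free system} is a space $\bigoplus_iM_i$ with an on-site polarization $J_0$, where the total dimension within distance $R$ of the origin grows at most polynomially in $R$. Let $\cR[Y]$ be the algebra of operators $T$ with
\[
\|1_AT1_B\|\le C_k\,\big(1+d(A,B)+d(A,Y)\big)^{-k}
\]
for all $k$ and all unit cubes $A,B$. This is a smooth version of the Roe algebra localized near $Y$. Let $\cK[Y]$ be the theory of smooth families of polarizations with $J-J_0\in\cR[Y]$, and put $\cK=\cK[\R^3]$.

The fermionic groups $\Pin^+_n$ define a map $BO\to B\Gamma$, which identifies $B\Gamma$ with $BO/B\Spin$. Let $B$ be a space over $B\Gamma\times BO(3)$. Write $\Omega_n(B)$ for the bordism group of closed manifolds $N\to B$ with an identification of the map $N\to B\Gamma$ with that of $\nu_N\oplus V$, where $\nu_N$ is the stable normal bundle. The Freed--Hopkins group \cite{FH,FHspatial,Debray} is the Anderson dual group $\mho(B)$, which fits into
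\[
0\to\Ext(\Omega_4(B),\Z)\to\mho(B)\to\Hom(\Omega_5(B),\Z)\to0 .
\]

\begin{proposition}\label{prop:K}
\begin{enumerate}
\item[(a)] If $Y$ is half of a linear subspace, then $\cK[Y]\simeq0$. The square obtained by dividing a linear subspace into two halves is cartesian, and $\cK[0]=O/U$. In particular $\pi_n\cK=0,\Z,\Z_2,\Z_2,0,\Z$ for $n=0,\dots,5$.
\item[(b)] With its action of $\Gamma\times O(3)$, the spectrum $\cK$ is the connective cover of $\Sigma KO\simeq\Sigma^5I_\Z KO$, twisted dually to $\Omega_*$. The dual of the twisted Atiyah--Bott--Shapiro map gives an isomorphism $H^0(B;\tau_{\le5}\cK)\cong\mho(B)$.
\end{enumerate}
\end{proposition}

This summarizes known facts. Part (a) is coarse Mayer--Vietoris \cite{HRY,Kubota17}, in the description of $K$-theory by polarizations \cite{Stehouwer}. Part (b) combines the equivariant coarse index isomorphism for $\R^3$, the Anderson self-duality of $KO$ and the twisted orientation \cite{HJ}. It uses that $M\Spin\to ko$ is an isomorphism on homotopy groups below degree eight.

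\begin{definition}
The \emph{Freed--Hopkins invariant} $\FH_G(J_1,J_2)\in\mho(BG_b)$ is the image in $H^0(BG_b;\tau_{\le5}\cK)$ of the Borel class of the polarization $J$ in \eqref{eq:double}.
\end{definition}

In other words, we apply the Atiyah--Segal map followed by the dual Atiyah--Bott--Shapiro map. Finally, the lowest homotopy group of $\cK$ defines an equivariant map $c\colon\tau_{\le5}\cK\to\Sigma H\Q_w$. On $BL$ it records the weak Chern numbers.

\section{Invertible states in the plane}\label{sec:plane}

\subsection{Planar systems}

Following the idea of \cite{Sopenko25}, we remember only the direction in which a site lies. A \emph{planar system} is a countable set $\Lambda$ with on-site data $(H_i,\Omega_i)$ and a map $\nu\colon\Lambda\to D^2$ to the closed unit disc. Two maps $\nu$ are identified if their difference tends to zero at infinity. A subset of $\Lambda$ is \emph{near} a closed set $C\subseteq D^2$ if $d(\nu(i),C)\to0$ on it; near $\emptyset$ means finite. A lattice system, or the Fock spaces of a free system, give a planar system in which $\nu(i)$ is the projection of $x_i/|x_i|$ to $\Pi$.

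A \emph{layer} is given by disjoint finite blocks $B\subseteq\Lambda$ with $\operatorname{diam}\nu(B)\to0$, and a continuous family of even unitaries on each block, parametrized by a simplex. An \emph{inner family} is conjugation by a norm-continuous family of even unitaries in $\cA(\Lambda)$. For closed $C\subseteq S^1$, let $\cG[C]$ be the simplicial group generated by inner families and by layers supported near $C$. It is connected, and it is normal in $\cG[S^1]$. Each of its elements is a product of layers and one inner family.

Let $C_\pm$ be the upper and lower closed half-circles, with endpoints $p,q$, and let $D_-$ be the closed lower half-disc. Split $\Lambda=\Lambda_+\sqcup\Lambda_-$ with $\Lambda_-=\nu^{-1}(D_-)$. Sorting the blocks shows that every $\gamma\in\cG[S^1]$ factors as
\begin{equation}\label{eq:factor}
\gamma=\delta\,\gamma_+\gamma_-,\qquad\delta\in\cG[p,q],\quad\gamma_\pm\in\cG[C_\pm]\text{ supported in }\Lambda_\pm .
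\end{equation}

Two families of states $\phi_t,\phi'_t$ \emph{agree off} $C$ if there is a set $\Lambda'$ near $C$ such that
\[
\sup_t\big\|(\phi_t-\phi'_t)|_{\Lambda\setminus(\Lambda'\cup F)}\big\|\to0
\]
as the finite set $F$ exhausts $\Lambda$. This relation is preserved by stacking and by $\cG[S^1]$. If $\gamma\in\cG[C]$, then $\phi_t\gamma_t$ agrees with $\phi_t$ off $C$.

\begin{definition}\label{def:E}
A pure state $\phi$ is \emph{invertible} if $\phi\otimes\phi'=\omega_0\gamma$ for some state $\phi'$ and some $\gamma\in\cG[S^1]$. The theory $\cE$ consists of the families $\phi\gamma_t$ with $\phi$ invertible and $\gamma\in\cG[S^1]$. The subtheory $\cE[C]$ consists of the families which agree with $\omega_0$ off $C$.
\end{definition}

Agreement with the vacuum can be tested by the projection onto the vacuum of the sites in question. Hence $\cE=\cE[S^1]$ and $\cE[C]\cap\cE[C']=\cE[C\cap C']$.

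\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] A norm-continuous family of homogeneous unit vectors in an irreducible graded representation is the orbit of one vector under an inner family.
\item[(b)] A weak-$*$ continuous family of pure states which agrees with $\omega_0$ off $\emptyset$ is a norm-continuous family of vector states in the vacuum representation.
\item[(c)] A finite complex in $\cE[C]$ can be deformed to states which equal the vacuum outside one set near $C$. On each simplex the deformation is an inner family.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Kadison transitivity with parameters \cite{Spiegel}, applied to the even subalgebra. In (b), the family is the uniform norm limit of $\phi_t|_F\otimes\omega_0$. For (c), choose $\Lambda'$ near $C$ so that the projection $P$ onto the vacuum of $\Lambda\setminus\Lambda'$ has expectation above $1/2$ throughout. Apply $P+s(1-P)$ to the state vectors, normalize, and let $s$ decrease to $0$. On these vectors $P$ is uniformly approximated by finitely supported projections. So the resulting vectors are norm-continuous, and (a) applies.
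\end{proof}

\subsection{An Eilenberg swindle}

\begin{lemma}\label{lem:swindle}
If $C\subsetneq S^1$ is a closed arc or a point, then $\cE[C]\simeq0$.
\end{lemma}

\begin{proof}
Choose a retraction $r\colon D^2\to C$ and a contraction $h\colon C\times[0,1]\to C$. Let $\phi$ be a finite complex of states in $\cE[C]$. By Lemma \ref{lem:basic}(c) and a swap path we may replace $\nu$ by $r\nu$. We do the same for the systems carrying the inverses, and include these in $\Lambda$. This also shows that $\cE[C]$ is grouplike.

Only finitely many layers and inner families occur. Choose an exhaustion $F_1\subseteq F_2\subseteq\cdots$ by finite sets with two properties: every block meeting $F_n$ lies in $F_{n+1}$, and every inner family is within $2^{-n}$ of one supported in $F_n$. Put $\ell(i)=\min\{n:i\in F_n\}$. Give the site $(i,n)\in\Lambda\times\{0,1,\dots\}$ the direction
\[
h\big(\nu(i),\min(1,n/\ell(i))\big).
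\]
The copies of a layer together form a layer. The copies of an inner family together form a layer times an inner family, because all of $F_n\times\{n\}$ has a single direction. Hence the infinite stack $\phi^\infty$ is a complex in $\cE[C]$. The shift $(i,n)\mapsto(i,n+1)$ changes directions by an amount tending to zero. Therefore $[\phi]+[\phi^\infty]=[\phi^\infty]$, and $[\phi]=0$.
\end{proof}

\subsection{States on one and two rays}

Along a single ray every finite block is allowed. The next lemma is a version with parameters of the homogeneity of pure state spaces \cite{KOS}.

\begin{lemma}\label{lem:ray}
Suppose $\Lambda$ is near $p$. After adding ancillas, every weak-$*$ continuous family $\xi_t$ of pure states over a simplex has the form $\omega_0\gamma_t$ with $\gamma\in\cG[p]$.
\end{lemma}

\begin{proof}
All new sites get the direction $p$. First add infinitely many fermionic modes. For a finite set $F$, let $F'$ be a new conjugate copy of $F$. Let $v_F(t)$ be the even vector on $F\sqcup F'$ which purifies $\xi_t|_F$ by the square root of its density matrix.

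Fix $\epsilon>0$. For each $t$, an even unitary on $F'\sqcup(\Lambda\setminus F)$ in the GNS representation moves the purification of $F$ into $F'$. By Kaplansky density there is a finitely supported even unitary after which the projection onto $v_F(t)$ has expectation above $1-\epsilon$. This persists for nearby $t$. Choose finitely many such unitaries $u_a$ and a subordinate partition of unity $f_a$. Add an even register, rotate it to $\sum_a\sqrt{f_a(t)}\,|a\rangle$, and apply $u_a$ controlled on the register. This is one continuous family of gates which works for all $t$.

Do this for an exhaustion $F_1\subseteq F_2\subseteq\cdots$ with $\epsilon_k=100^{-k}$. Choose $F_{k+1}$ to contain all sites of $\Lambda$ touched by the $k$th gate. The gates are then disjoint and form a layer. Let $L_k$ consist of $F_k$, $F_k'$ and the ancillas of the earlier gates. After the layer, the state has weight above $1-\epsilon_k$ on a continuous even vector $\lambda_k(t)$ of $L_k$, namely the image of $v_{F_k}(t)$ under the earlier gates.

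Let $\mu_1=\lambda_1$, and let $\mu_{k+1}$ be the normalized partial inner product $\langle\lambda_k|\lambda_{k+1}\rangle$, a vector on $L_{k+1}\setminus L_k$. The state has weight $1-O(\epsilon_k)$ on $\mu_{k+1}$. A second layer rotates each $\mu_k(t)$ to the vacuum. Since the errors are summable, the result agrees with $\omega_0$ off $\emptyset$. It has nonzero overlap with the vacuum vector, so it has even parity. Now apply Lemma \ref{lem:basic}(a,b).
\end{proof}

Let $\kappa$ be the fully dimerized Kitaev chain running from $p$ to $q$.

\begin{lemma}\label{lem:line}
After adding ancillas, every simplex of $\cE[p,q]$ has the form $\omega_0\gamma_t$ or $\kappa\gamma_t$ with $\gamma\in\cG[p,q]$. The two cases exclude each other.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(c) we may assume that the family $\xi_t$ lives on $\Lambda_p\sqcup\Lambda_q$, with the two sets near $p$ and $q$. Layers spread these sets to sets with finite intersection. So $\xi_t$ agrees off $\emptyset$ with the product of its two restrictions. This is the split property. It implies that $\cA(\Lambda_p)$ and $\cA(\Lambda_q)$ generate graded factors of type I, either both of the even type $B(H)$ or both of the odd type $B(H)\otimes\C l_1$ \cite{BourneOgata}. The type is invariant under $\cG[p,q]$ and is changed by stacking with $\kappa$.

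Fix a parameter $s$ and suppose the type at $s$ is even. By Lemma \ref{lem:ray}, after fixed automorphisms of the two rays, $\xi_s$ is a vector state in the vacuum representation. Given $\epsilon$, there are a large finite set $F$ and a homogeneous vector $v$ on $F$ such that
\[
\big\|\xi_t-\omega_v\otimes\xi_t|_{\Lambda_p\setminus F}\otimes\xi_t|_{\Lambda_q\setminus F}\big\|<\epsilon
\]
for all $t$ near $s$. Indeed $\xi_t|_F$ is almost pure, and the correlations outside $F$ are uniformly small. Since $\xi_t$ is pure, the density matrices of the last two factors have an eigenvalue close to one. This is impossible in the odd type, so the type is locally constant. It also shows that $\xi_t$ is close in norm to $\omega_v\otimes\eta^p_t\otimes\eta^q_t$ with $\eta^p_t,\eta^q_t$ pure.

It follows that the Schmidt coefficients of $\xi_t$ are continuous. Where the largest one is simple, its Schmidt states $\xi^p_t,\xi^q_t$ are weak-$*$ continuous. On a compact set of such parameters, $\xi_t$ agrees with $\xi^p_t\otimes\xi^q_t$ off $\emptyset$. We can make the largest coefficient simple near any given parameter by a fixed inner automorphism. Lemmas \ref{lem:ray} and \ref{lem:basic} then give $\xi_t=\omega_0\gamma_t$ locally in $t$; an odd vector is absorbed using Lemma \ref{lem:ray}.

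These local expressions are patched as in the homotopy lifting property of a fibre bundle. Identify the simplex with a cube and subdivide it into small cubes, each of which retracts by a map $r$ onto its intersection with the earlier ones. If $\gamma$ works on the earlier cubes and $\delta$ on the next one, use $\gamma_{r(t)}\delta_{r(t)}^{-1}\delta_t$ there. In the odd case, apply the result to $\xi_t\otimes\kappa$ and to $\kappa\otimes\kappa$.
\end{proof}

\subsection{Homotopy groups}

We will use the following fact several times.
\begin{enumerate}
\item[(B)] Let $f\colon X\to Y$ be equivariant for a simplicial group, and suppose every simplex of $Y$ is a translate of a constant one. Then $f$ is a fibre bundle, so its fibres are its homotopy fibres.
\end{enumerate}
Let $\cQ$ be the quotient of $\cE$ by agreement off $D_-$. It depends on a system only up to adding or removing sites near $D_-$, and we regard it as a theory on such germs of systems.

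\begin{proposition}\label{prop:homotopy}
The map $\cE\to\cQ$ is an equivalence. The squares
\[
\begin{tikzcd}
{\cE[p,q]}\ar[r]\ar[d]&{\cE[C_+]}\ar[d]\\{\cE[C_-]}\ar[r]&\cE
\end{tikzcd}
\qquad
\begin{tikzcd}
{\cE[\emptyset]}\ar[r]\ar[d]&{\cE[p]}\ar[d]\\{\cE[q]}\ar[r]&{\cE[p,q]}
\end{tikzcd}
\]
are cartesian. We have $\pi_n\cE=\Z_2,\Z_2,0,\Z$ for $n=1,2,3,4$, and $\pi_n\cE=0$ for $n>4$.
\end{proposition}

\begin{proof}
By \eqref{eq:factor}, every simplex of $\cQ$ is a $\cG[C_+]$-translate of a constant one. By (B), the maps $\cE\to\cQ$ and $\cE[C_+]\to\cQ$ are fibre bundles. Their fibres over the vacuum are $\cE[C_-]\simeq0$ and $\cE[p,q]$. Since $\cE$ is grouplike and surjects onto $\cQ$, this gives the equivalence and the first square. For the second square, use the quotient of $\cE[p,q]$ by agreement off $q$, the group $\cG[p]$ and Lemma \ref{lem:line}.

The off-diagonal corners are contractible by Lemma \ref{lem:swindle}. Lemma \ref{lem:line} gives $\pi_0\cE[p,q]=\Z_2$. By Lemma \ref{lem:basic}, $\cE[\emptyset]$ is the space of homogeneous lines in an infinite-dimensional super Hilbert space, which is $\Z_2\times\C P^\infty$.
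\end{proof}

We make no claim about the size of $\pi_0\cE$.

\section{Time reversal and reflections}\label{sec:crt}

\subsection{Canonical purification for fermions}

Let $\rho$ be a state on $\cA(\Lambda)$ whose von Neumann algebra $\mathcal M$ is a graded factor. This holds for the restriction of a pure state to any set of sites. Let $(\mathcal M,\mathcal H,\sJ,\cP)$ be the standard form \cite{Haagerup}, and let $\Theta$ be the standard implementation of the grading. Put
\[
Z=\frac{1+i\Theta}{1+i},\qquad j=Z\sJ .
\]
Then $j^2=1$, and $j\mathcal Mj$ is the graded commutant of $\mathcal M$. Let the conjugate system $\bar\Lambda$ act by $\bar a=jaj$. The vector in $\cP$ representing $\rho$ is even, and it defines a pure state $\Pur(\rho)$ on $\Lambda\sqcup\bar\Lambda$. This is the graded version of Woronowicz's purification \cite{Woronowicz}. It has the following properties.
\begin{enumerate}
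\item[(P1)] It is natural for even isomorphisms and compatible with stacking. Indeed, $\sJ$ and $Z$ for a graded tensor product differ from $\sJ_1\otimes\sJ_2$ and $Z_1\otimes Z_2$ by the same Koszul sign, so $j=j_1\otimes j_2$.
\item[(P2)] It is invariant under the antilinear exchange $j$ of $\Lambda$ and $\bar\Lambda$. The standard implementation $T$ of an antilinear isomorphism satisfies $TZ=Z^*T$, and hence $Tj=\Theta jT$.
\item[(P3)] Vectors $\xi,\zeta\in\cP$ satisfy $\|\xi-\zeta\|^2\le\|(\omega_\xi-\omega_\zeta)|_{\mathcal M}\|$.
\end{enumerate}

\begin{lemma}\label{lem:cone}
Let $\xi\in\cP$ be even and nonzero. Sums of vectors $a\sJ a\sJ\xi$, with $a\in\cA(\Lambda)$ homogeneous, are dense in the even part of $\cP$.
\end{lemma}

\begin{proof}
Let $\zeta=\sJ\zeta$ be even and pair nonnegatively with these vectors. By Hahn--Banach it suffices to show $\zeta\in\cP$. By parity and Kaplansky density, the pairing is nonnegative for all $a\in\mathcal M$. Write $\zeta=\zeta_+-\zeta_-$ with $\zeta_\pm\in\cP$ of orthogonal supports $s(\zeta_\pm)$. If $a\in s(\zeta_-)\mathcal M$, then $a\sJ a\sJ\xi$ is a positive vector supported in $s(\zeta_-)$. It is orthogonal to $\zeta_+$, hence to $\zeta_-$, hence it is zero. So $s(\zeta_-)\mathcal Ms(\xi)=0$. Since $\mathcal M$ is a graded factor, $\zeta_-=0$.
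\end{proof}

Note that $a\sJ a\sJ\xi$ equals $a\bar a\xi$ up to a phase which depends only on the parity of $a$.

\subsection{Positive boundaries}

Purifying a half-plane gives a boundary for $\phi\otimes\bar\phi$. Purification is not weak-$*$ continuous, so we cannot simply apply it to families. We consider the space of all such boundaries instead.

\begin{definition}
A \emph{positive boundary} of a simplex $\phi\in\cE(\Lambda)$ is a simplex $b\in\cE[C_+](\Lambda\sqcup\bar\Lambda)$ which agrees with $\phi\otimes\bar\phi$ off $D_-$ and satisfies $b_t=\Pur(b_t|_\Lambda)$ for every $t$. Let $\cW$ be the theory of pairs $(\phi,b)$.
\end{definition}

\begin{proposition}\label{prop:boundary}
The forgetful map $\cW\to\cE$ is an equivalence.
\end{proposition}

\begin{proof}
Consider the group of pairs $(\gamma,\gamma_+)\in\cG[S^1]\times\cG[C_+]$ with $\gamma\gamma_+^{-1}\in\cG[C_-]$. It acts on $\phi$ by $\gamma$ and on $b$ by $\gamma_+\otimes\bar\gamma_+$, and it surjects onto $\cG[S^1]$. So the map is a fibre bundle by (B). It is an $E_\infty$-map with grouplike target. Hence it suffices to show that it is onto on vertices and that its fibre over the vacuum is contractible.

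\emph{Existence.} Let $\phi\otimes\phi'=\omega_0\delta\gamma_+\gamma_-$ as in \eqref{eq:factor}. Put $b=\Pur(\phi|_{\Lambda_+}\otimes\omega_0)$, and define $b'$ likewise. The state $\omega_0\delta$ is unitarily equivalent to a product of a state near $p$, a state near $q$ and the vacuum. By (P1), it follows that
\[
b\otimes b'=\big(\Pur(\rho^p)\otimes\Pur(\rho^q)\otimes\omega_0\big)(\gamma_+\otimes\bar\gamma_+)
\]
up to an inner automorphism, where $\rho^p,\rho^q$ live near $p,q$. By Lemma \ref{lem:ray} this state is invertible, and so $b$ is invertible. The formula also shows that $b$ agrees with the vacuum off $C_+$ and with $\phi\otimes\bar\phi$ off $D_-$.

\emph{Decoupling the two ends.} Take a finite complex in the fibre over the vacuum. It consists of families $b_t=\Pur(\rho_t)$ in $\cE[p,q]$. By Lemma \ref{lem:line} there is a decomposition $\Lambda=\Lambda_p\sqcup\Lambda_q\sqcup\Lambda_0$ such that on each simplex $b_t=\omega_{\xi_t}\pi_t$. Here $\xi_t$ is a continuous homogeneous vector in the fixed Hilbert space of $\omega_0$ or $\kappa$. The representation $\pi_t$ is the fixed one composed with layers which act separately on the doubles of $\Lambda_p$ and $\Lambda_q$. For each $t$ this Hilbert space is a standard form of $\pi_t(\cA(\Lambda))''$, with a cone $\cP_t$ containing $\xi_t$. We measure parity relative to $\xi_t$. Put
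\[
\sigma_t=\rho_t|_{\Lambda_p}\otimes\rho_t|_{\Lambda_q}\otimes\omega_0 .
\]
Then $\sigma_t=\tau_t\pi_t|_{\cA(\Lambda)}$, where $\tau_t$ is the product of the two restrictions of $\omega_{\xi_t}$ with the vacuum. The $\tau_t$ are a norm-continuous family of normal states. Let $\zeta_t\in\cP_t$ represent $\sigma_t$.

We claim that $\zeta_t$ is continuous. Fix $s$. In what follows, $\approx$ denotes an error which can be made arbitrarily small. By Lemma \ref{lem:cone} there is a finite sum $x$ of elements $a\bar a$, with phases, such that $\pi_t(x)\xi_t\in\cP_t$ for all $t$ and $\pi_s(x)\xi_s\approx\zeta_s$. Truncating the spectral decomposition gives $\tau_s\approx\sum_{k\le m}\omega_{\eta_k}\le\tau_s$ with $\eta_k$ homogeneous. By the Radon--Nikodym theorem in the commutant, $\eta_k=y_k\zeta_s$ for homogeneous $y_k\in\pi_s(\cA(\bar\Lambda))''$ with $\sum y_k^*y_k\le1$. By Kaplansky density we may take $y_k\in\cA(\bar\Lambda)$ at the cost of a small error. Then
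\[
\eta_k\approx\pi_t(y_kx)\xi_t\qquad\text{for all $t$ near $s$.}
\]
The $y_k$ commute with the even part of $\cA(\Lambda)$. So the functional which $\pi_t(x)\xi_t$ induces on $\cA(\Lambda)$ dominates one which is close in norm to $\sigma_t$. Its total mass is close to one, so it is itself close to $\sigma_t$. By (P3), $\zeta_t\approx\pi_t(x)\xi_t$ for $t$ near $s$. This proves the claim.

The normalized segment from $\xi_t$ to $\zeta_t$ stays in $\cP_t$. Its states depend only on $b_t$, so these segments fit together over the whole complex. We have deformed the complex within the fibre to $\Pur(\rho_t|_{\Lambda_p})\otimes\Pur(\rho_t|_{\Lambda_q})\otimes\omega_0$.

\emph{Contracting each end.} Add infinitely many vacuum copies of $\Lambda_p$, all in the direction $p$. During the time interval $[n,n+1]$, move the state from the $n$th copy to the next by the swap path $u\otimes\bar u$. This preserves canonical purifications, and the states converge weak-$*$ to the vacuum. By Lemma \ref{lem:ray} the homotopy over $[0,\infty]$ lies in $\cE[p]$. Treating $q$ in the same way contracts the complex.
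\end{proof}

\subsection{Thom isomorphisms}

Let $E_n\subset\Pin^+_n$ be the fermionic group generated by $n$ time-reversing elements of square one which commute up to $(-1)^F$; it is called $E_{n,0}$ in \cite{DKS}. It defines a map $\Z_2^n\to\Gamma$. Let $W$ be the sum of the sign representations of $\Z_2^n$. The two coordinate reflections of $D^2$ generate a group $\Z_2^2$, with sign representations $\sigma_1,\sigma_2$.

\begin{theorem}\label{th:crt}
As a spectrum with an action of $\Z_2^n\times\Z_2^2$, $\cE$ is equivalent to
\[
S^{\,n-W}\wedge S^{\,\sigma_1+\sigma_2-2}\wedge\cE,
\]
where the action on the last factor is trivial. In particular, complex conjugation and all reflections act by $-1$ on $\pi_*\cE$.
\end{theorem}

\begin{proof}
Let $r$ be the reflection exchanging $C_+$ and $C_-$, with sign representation $\sigma$. Let $r$ act trivially on $\cQ$, and consider the equivariant maps
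\[
\cE\longrightarrow\Z_{2+}\wedge\cQ\longrightarrow\cQ,\qquad\phi\longmapsto(\phi,r\phi)\longmapsto\phi\otimes r\phi .
\]
By \eqref{eq:factor}, the composite is the germ of the state obtained from $\phi$ by folding the disc onto its upper half. So it factors equivariantly through $\cE[C_+]\simeq0$. We get a map from $\cE$ to the fibre $S^{\sigma-1}\wedge\cQ$ of the second arrow. It is an equivalence because $\cE\to\cQ$ is one. The construction commutes with $\Gamma$ and with the other coordinate reflection, to which we then apply the same argument. This accounts for $\Z_2^2$.

Next let $j$ be the last generator of $E_n$, with sign representation $\sigma$. Write $\cE'$ for $\cE$ with the given action of $\Z_2^{n-1}$ and the trivial action of the last factor. The map $\phi\mapsto\phi\otimes j\phi$ is the equivariant composite
\begin{equation}\label{eq:norm}
\cE'\xrightarrow{\ \mathrm{transfer}\ }\Z_{2+}\wedge\cE'\longrightarrow\cE .
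\end{equation}
The relations in (P2) are exactly the relations between $j$ and the earlier generators. Hence $\Z_2^{n-1}$ acts on $\cW$, the last factor acts trivially, and both $\cW\to\cE'$ and $\cW\to\cE[C_+]$ are equivariant. By the definition of $\cW$, the composite
\[
\cW\xrightarrow{\ \simeq\ }\cE'\longrightarrow\cE\xrightarrow{\ \simeq\ }\cQ
\]
factors through $\cE[C_+]\simeq0$. So \eqref{eq:norm} is equivariantly null. We get a map to $\cE$ from the cofibre $S^{1-\sigma}\wedge\cE'$ of the transfer. It is an equivalence, because the second arrow of \eqref{eq:norm} is the identity on one summand. Induction on $n$ gives the formula. Finally, every reflection of $D^2$ is conjugate to $r$ by a rotation.
\end{proof}

\section{From three dimensions to two}\label{sec:reduction}

Everything in this section is equivariant for $\Gamma$ and for the discrete group $O(2)\times O(1)$ preserving $\Pi$. Let $\sigma_3$ be the sign representation of $O(1)$. This factor acts trivially on planar systems. Put
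\[
\cI=S^{\sigma_3}\wedge\cE .
\]

\subsection{Second quantization}

Decompositions of the following kind appear in \cite{HHKL,NO}.

\begin{lemma}\label{lem:circuit}
Let $Y\subseteq\Pi$ be a closed cone. Then $\Ev[Y]\subseteq\cG[Y\cap S^1]$. The Bogoliubov automorphisms generated by paths in $\cR[Y]$ also lie in $\cG[Y\cap S^1]$.
\end{lemma}

\begin{proof}
Write generators as sums of terms supported in balls, with norms decaying rapidly in the radius. Let $Y'=\{x:d(x,Y)\le|x|^{1/2}\}$. Choose four partitions of $\R^3$ into cells of diameter $O(1+|x|^{1/2})$, such that every large $x$ has distance at least $\epsilon|x|^{1/2}$ from the walls of one of them. They can be obtained from a triangulation of mesh $|x|^{1/2}$, using neighbourhoods of the simplices of each dimension.

Take the first partition and keep only the terms supported in $Y'$ and in a single cell. They generate a layer. By (E2), the quotient of the evolution by this layer is confined near the union of the walls and the complement of $Y'$. It is also still confined near $Y$. Repeat this with the other three partitions. The final remainder is confined near five sets, and every large $x$ is at distance at least a constant times $|x|^{1/2}$ from one of them. So its generator is norm summable and it is an inner family.

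The same argument applies on one-particle space. By polynomial growth the final generator is of trace class, so its second quantization is inner \cite{Araki}.
\end{proof}

A simplex of $\cK[Y]$ is the orbit of a vertex under paths in $\cR[Y]$, and $\cK[Y]$ is grouplike. So $J\mapsto\psi_J$ defines maps $\cK[Y]\to\cE[Y\cap S^1]$ for $Y\subseteq\Pi$. Since $\cK\simeq S^{\sigma_3}\wedge\cK[\Pi]$, we obtain a map $\cK\to\cI$.

\begin{proposition}\label{prop:free}
This map factors through a map $\Phi\colon\tau_{\le5}\cK\to\cI$, which is an isomorphism on $\pi_n$ for all $n\ne1$.
\end{proposition}

\begin{proof}
It factors because $\pi_n\cI=0$ for $n>5$. Both spectra are connected. Second quantization maps the squares of Proposition \ref{prop:K}(a) to those of Proposition \ref{prop:homotopy}. On $\pi_2$ it sends the Kitaev chain to $\kappa$. On higher groups it is the map $O/U\to\Z_2\times\C P^\infty$ which sends a polarization to its ground state line. This is an isomorphism on $\pi_0$ and $\pi_1$. It is one on $\pi_2$ because $SO(4)/U(2)$ maps bijectively to the projective line of $\bigwedge^{\mathrm{ev}}\C^2$.
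\end{proof}

\subsection{Short-range entangled states}

On lattice systems, let $\cS$ and $\cS[Y_\pm]$ be the orbits of the vacuum under $\Ev[\R^3]$ and $\Ev[Y_\pm]$. Put $\cS[\Pi]=\cS[Y_+]\cap\cS[Y_-]$. Define $\cS_f$, $\cS_f[Y_\pm]$ and $\cS_f[\Pi]$ in the same way for polarizations, on free systems of bounded density.

\begin{lemma}\label{lem:pump}
Every simplex of $\cS[\Pi]$ is a simplex of $\cE$.
\end{lemma}

\begin{proof}
Let $\phi_t=\omega_0\alpha_t=\omega_0\beta_t$ with $\alpha\in\Ev[Y_+]$ and $\beta\in\Ev[Y_-]$. Then $\chi=\alpha\beta^{-1}$ fixes $\omega_0$.

Take two copies of the system, and let $X$ swap them on $Y_+$. The evolution $(\chi\otimes1)X(\chi^{-1}\otimes1)X$ fixes the vacuum. By (E3) it equals $\alpha\otimes\alpha^{-1}$ modulo $\Ev[\Pi]$. So $\phi_t\otimes\omega_0\alpha_t^{-1}$ lies in the $\Ev[\Pi]$-orbit of the vacuum, and $\phi_t$ is invertible by Lemma \ref{lem:circuit}.

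It remains to write $\phi_t=\phi_{t_0}\gamma_t$ with $\gamma\in\Ev[\Pi]$. This is an instance of the local Noether theorem of \cite{KS}, which has a short proof here. Let $n_i=1-|\Omega_i\rangle\langle\Omega_i|$, and let $\tau_s$ be the $2\pi$-periodic on-site flow generated by $\sum_in_i$. For a derivation $\delta$ with terms $h_i$, put
\[
k_i=\frac1{2\pi}\int_0^{2\pi}\tau_s(h_i)\,ds+\int_0^{2\pi}\Big(1-\frac s{2\pi}\Big)\tau_s\big(\delta(n_i)\big)\,ds .
\]
The $k_i$ generate $\delta$, because $\frac d{ds}\sum_i\tau_s(h_i)=-\sum_i\tau_s(\delta(n_i))$ as derivations. If $\omega_0\delta=0$, then $\omega_0(a\delta(n_i))=0$ for all $a$, so the vacuum is an eigenvector of every $k_i$. Let $R_+\delta$ be generated by the $k_i$ with $x_i\in Y_+$, and let $R_-\delta=\delta-R_+\delta$.

Differentiate along a ray from a vertex $t_0$. We have $\dot\alpha=\delta_+\alpha$ and $\dot\chi=(\delta_+-\delta_-)\chi$, with $\delta_\pm$ confined near $Y_\pm$. Since $\chi$ fixes $\omega_0$, we get $\omega_0R_+(\delta_+-\delta_-)=0$. Therefore
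\[
\omega_0\delta_+=\omega_0\delta_0,\qquad\delta_0=R_-\delta_++R_+\delta_- ,
\]
and $\delta_0$ is confined near $\Pi$. Hence $\dot\phi=\phi\,(\alpha^{-1}\delta_0\alpha)$. Integrating along the rays gives $\gamma$.
\end{proof}

\begin{proposition}\label{prop:square}
There is an equivariant commutative square
\[
\begin{tikzcd}
\cS_f\ar[r]\ar[d]&\tau_{\le5}\cK\ar[d,"\Phi"]\\ \cS\ar[r]&\cI
\end{tikzcd}
\]
in which the top map comes from the inclusion and the left map is second quantization.
\end{proposition}

\begin{proof}
By (E1) and (E2), $\cS/\Ev[Y_-]$ is a single orbit of $\Ev[Y_+]$. By (B), the maps to it from $\cS$ and $\cS[Y_+]$ are fibre bundles, with fibres $\cS[Y_-]$ and $\cS[\Pi]$. So the four theories form a cartesian square. Since $\cS$ is connected, it is a pushout of spectra. Mapping both $\cS[Y_\pm]$ to zero and using Lemma \ref{lem:pump} gives
\[
\cS\to S^{\sigma_3}\wedge\cS[\Pi]\to\cI .
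\]
The same argument applies to $\cS_f$. Its square maps to the squares of $\cS$ and of $\cK$, and both resulting maps $\cS_f[\Pi]\to\cE$ are $J\mapsto\psi_J$.
\end{proof}

\section{Free and interacting phases compared}\label{sec:comparison}

\subsection{Two universal symmetry groups}

Let $D=\Q/\Z\rtimes\Z_2\subset O(2)$ and $K=D\times O(1)$, as discrete groups. Put $U=\Gamma\times K$. It carries the character $w=\theta+w_1(V)$. Let $U'$ be either $U$ or $\ker w$. The definition of $\Omega_*$ gives
\[
\Omega_*(BU)=\Omega^{O}_*(BK),\qquad\Omega_*(B\ker w)=\Omega^{SO}_*(BK).
\]
Call a manifold $N\to BK$ \emph{split} if $\nu_N$ is stably a sum of line bundles and the map lifts to the diagonal subgroup $\Z_2^3\subset K$.

\begin{lemma}\label{lem:SW}
Let $x\in\mho(BU')$ be nonzero. Then there are a class $v\in H^4(BU';\Z_2)$ and a split manifold $N$ in $\Omega_4(BU')$ with $\langle v,[N]\rangle\ne0$, such that $x$ is the image of the Bockstein $\beta v$ under the map $H^5(BU';\Z_w)\to\mho(BU')$ given by the top homotopy group of $\tau_{\le5}\cK$.
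\end{lemma}

\begin{proof}
With finite coefficients, $BK$ has the homology of $BO(2)\times BO(1)$. In particular $B\Z_2^3\to BK$ is onto in mod $2$ homology. The ring $\Omega^O_*$ is generated by real projective spaces and Milnor hypersurfaces, whose normal bundles are sums of line bundles. So every class in $\Omega^O_*(BK)$ is a sum of split classes.

In the oriented case, $\Omega^{SO}_4(BK)=\Z\oplus H_4(BK;\Z)$. The second summand equals $H_5(BK;\Q/\Z)$, which is the torsion subgroup of $H_4(BO(2)\times BO(1);\Z)$. This is a finite group of exponent two. The exact sequences of Rohlin and Wall \cite{CF} now give two facts. First, the torsion subgroup of $\Omega^{SO}_4(BK)$ injects into $\Omega^O_4(BK)$. Second, each torsion class is obtained from a class of $\Omega^O_5(BK)$ by taking the hypersurface dual to $w_1$. A hypersurface of a split manifold is split.

In both cases, then, $\Omega_4(BU')$ is finitely generated, and its torsion subgroup is generated by split manifolds and injects into unoriented bordism. Since $\Omega_5(BU')$ is torsion, $x$ is a nontrivial character of this torsion subgroup. So it is given by a mod $2$ characteristic number, and it is nonzero on a split manifold. The classes $w_1,w_2$ of a manifold in $\Omega_4(BU')$ are pulled back from $BU'$. On $4$-manifolds they determine $w_3$ and $w_4$ by the Wu formulas. Hence the characteristic number is given by a class $v\in H^4(BU';\Z_2)$. The map from $H^5(BU';\Z_w)$ is dual to the Thom class $M\Spin\to H\Z$, so it sends $\beta v$ to $x$.
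\end{proof}

\begin{proposition}\label{prop:universal}
The map $\Phi\colon\mho(BU')\to H^0(BU';\cI)$ is injective.
\end{proposition}

\begin{proof}
Let $x\ne0$, and take $v$ and $N$ from Lemma \ref{lem:SW}. Write $\nu_N\oplus V$ stably as a sum $W$ of $n$ line bundles. Then $N\to BU'$ lifts to $BA$, where $A\subseteq\Z_2^n\times\Z_2^3$ is the preimage of $U'$. Let
\[
X=BA^{(W-n)-(V-3)}
\]
be the Thom spectrum. By Theorem \ref{th:crt},
\[
H^0(BA;\cI)\cong[X,\Sigma\cE].
\]
On the top homotopy group $\pi_5\Sigma\cE=\Z$ this is the ordinary Thom isomorphism, up to sign. So the restriction of $\Phi(x)$ to $BA$ is the composite
\[
X\xrightarrow{\ \beta v\ }\Sigma^5H\Z\longrightarrow\Sigma\cE .
\]
Since $\nu_N=W-V$ stably, the Pontryagin--Thom construction gives a class $[N]\in\pi_4X$. This group is finite, so the class extends to a map $S^4\cup_me^5\to X$ for some $m>0$. Because $\langle v,[N]\rangle\ne0$, the class $\beta v$ pulls back to a nonzero element of $H^5(S^4\cup_me^5;\Z)=\Z/m$. The universal coefficient sequence shows that
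\[
\Z/m=\pi_5(\Sigma\cE)/m\longrightarrow[S^4\cup_me^5,\Sigma\cE]
\]
is injective. Hence $\Phi(x)\ne0$.
\end{proof}

\subsection{Arbitrary symmetry groups}

\begin{proposition}\label{prop:injective}
Suppose the point group of $G$ lies in $K$. Then
\[
(\Phi,c)\colon\mho(BG_b)\longrightarrow H^0(BG_b;\cI)\oplus H^1(BG_b;\Q_w)
\]
is injective.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:free}, the map $\tau_{\le5}\cK\to\cI\oplus\Sigma H\Q_w$ is injective on $\pi_1$ and bijective on all other homotopy groups. So its fibre is the Eilenberg--MacLane spectrum, in degree zero, of
\[
P=(\pi_0\cE\oplus\Q)/\Z .
\]
The group $D$ is generated by reflections. By Theorem \ref{th:crt}, $U$ therefore acts on $P$ through the sign $w$.

Take $U'=\ker w$ if $w$ is trivial on $G$, and $U'=U$ otherwise. Then $BG_b\to BU$ lifts to $BU'$, and $P^{G}=P^{U'}$. An element $x$ of the kernel is the image of an element of $H^0(BG_b;P)=P^G$. Viewing that element in $P^{U'}$ shows that $x$ is pulled back from an element of the kernel for $U'$. The latter kernel is zero by Proposition \ref{prop:universal}.
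\end{proof}

\begin{theorem}\label{th:main}
Let $J_1,J_2$ be $\hat G$-symmetric polarizations with the same weak Chern numbers, and let $G\subseteq\hat G$ be a closed subgroup containing $(-1)^F$. If $J_1$ and $J_2$ are equivalent under $G$-symmetric interactions, then $\FH_G(J_1,J_2)=0$.
\end{theorem}

\begin{proof}
Put $x=\FH_G(J_1,J_2)$. We first reduce to point groups in $K$. For a prime $\ell$, consider the preimage in $G$ of a Sylow $\ell$-subgroup of the point group. Restriction to this subgroup followed by transfer is multiplication by its index plus a nilpotent operator, because $\tau_{\le5}\cK$ has finitely many nonzero homotopy groups. So $x$ vanishes if all these restrictions do. A finite $\ell$-subgroup of $O(3)$ preserves a line, and so it is conjugate into $K$. After rotating coordinates we may assume that the point group of $G$ lies in $K$.

The class $c(x)$ is restricted from $H^1(B\hat G_b;\Q_w)$, which injects into $H^1(BL;\Q)$. Since the weak Chern numbers agree, $c(x)=0$.

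Let $J,J_0$ be as in \eqref{eq:double}. Their difference in $KR^{-2}(T^3)$ consists of a fermion parity per unit cell and three weak Kitaev chain indices. These vanish after replacing $L$ by $2L$. So after adding ancillas $J$ is connected to $J_0$ through periodic polarizations, which need not be symmetric. Hence $J$ is a $G$-invariant point of $\cS_f$. It has a Borel class $y\in H^0(BG_b;\cS_f)$, which maps to $x$.

The evolution of Definition \ref{def:equivalent} takes $\psi_J\otimes\omega_0$ to $\psi_{J_2\oplus(-J_2)}\otimes\omega_0$. The rotation described after \eqref{eq:double} takes this state to the vacuum. Both paths are $G$-invariant, so $y$ maps to zero in $H^0(BG_b;\cS)$. By Proposition \ref{prop:square}, $\Phi(x)=0$. By Proposition \ref{prop:injective}, $x=0$.
\end{proof}

\begin{corollary}\label{cor:T}
Suppose $\hat G$ contains a time-reversing element which acts on $\R^3$ trivially or by a translation. Then $\FH_G$ is an invariant of equivalence under $G$-symmetric interactions, with no further hypothesis.
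\end{corollary}

\begin{proof}
Such an element changes the sign of the weak Chern numbers, so they vanish.
\end{proof}

\begin{example}[the tenfold way]
In three dimensions the five classes with nontrivial strong phases all contain a time-reversing symmetry in the sense of \cite{Stehouwer}. Table \ref{tab} lists the images of $\FH_G$ computed in \cite{FH}. Phases with different images remain distinct under all symmetric interactions, including those which break translation symmetry.
\end{example}

\begin{table}[h!]
\centering
\begin{tabular}{l|ccccc}
Symmetry class&DIII&AIII&CI&AII&CII\\\hline
Strong free phases&$\Z$&$\Z$&$\Z$&$\Z_2$&$\Z_2$\\
Image of $\FH_G$&$\Z_{16}$&$\Z_8$&$\Z_4$&$\Z_2$&$\Z_2$
\end{tabular}
\caption{The special case of tenfold way symmetries.}\label{tab}
\end{table}

\begin{remark}
Sheinbaum and Antol\'in Camarena \cite{SA} point out that crystalline free phases are classified by genuinely equivariant $K$-theory, whereas the Freed--Hopkins groups are of Borel type, and they question the latter on these grounds. The map $\FH_G$ is defined on the genuine groups. Theorem \ref{th:main} shows that, for fixed weak Chern numbers, every distinction it makes is present on the lattice.
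\end{remark}

\section{Outlook}\label{sec:outlook}

Three things are not proved here. The first is the converse of Theorem \ref{th:main}, which requires constructing interacting evolutions. The second is the invariance of the weak Chern numbers themselves. They enter as a hypothesis because our argument does not show that the $p+ip$ superconductor has infinite order in $\pi_0\cE$. The third is the case of four or more spatial dimensions. There the boundary produced by canonical purification has dimension at least two and may carry topological order, so Lemma \ref{lem:ray} has no direct analogue.

\end{document}
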